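\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\def\reals{{\mathbb R}}
\def\eps{{\varepsilon}}
\def\P{{\mathcal P}}
\def\H{{\mathcal H}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\T{{\mathcal T}}
\def\lead{\mathop{\mathrm{lead}}}

\begin{document}

\title{Realizing Davenport--Schinzel Sequences of Order Four\\
by Polynomials and by Kinetic Voronoi Diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a set of $n$ polynomials of degree four in one variable. The lower
envelope of $F$ has $O(n2^{\alpha(n)})$ pieces, by the bound on
Davenport--Schinzel sequences of order four; here $\alpha$ is the inverse
Ackermann function. We prove that this bound is attained. The same tight bound
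holds for $n$ parabolic arcs, for $n$ circular arcs, and for the outer boundary
of $n$ ellipses. This settles the order-four case of the problem of realizing
Davenport--Schinzel sequences geometrically. The largest lower bound previously
known for algebraic curves of bounded degree was $\Omega(n\alpha(n))$. For
polynomials of degree six we obtain $\Omega(n4^{\alpha(n)})$ pieces, more than
any sequence of order five allows. Finally, we show that the Delaunay
triangulation of $n$ points moving along polynomial trajectories of bounded
degree can change $\Omega(n^24^{\alpha(n)})$ times, under the Euclidean metric
and under every convex polygonal distance function.
\end{abstract}

\section{Introduction}

Let $F$ be a set of $n$ real functions of one variable, each defined on the
whole line or on an interval. The \emph{lower envelope} of $F$ is the pointwise
minimum of its members. A \emph{piece} of the envelope is a maximal interval
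over which the minimum is attained by one function, and the \emph{complexity}
of the envelope is its number of pieces. We denote by $E_s(n)$ the maximum
complexity for $n$ polynomials of degree at most $s$. We denote by $E^*_s(n)$
the maximum for $n$ \emph{arcs} of degree at most $s$, that is, restrictions of
such polynomials to closed intervals.

A \emph{Davenport--Schinzel sequence} of order $s$ is a sequence in which
adjacent symbols differ and no two symbols form an alternating subsequence of
length $s+2$. Let $\lambda_s(n)$ be the maximum length of such a sequence on
$n$ symbols. Listing the functions in the order in which they appear on the
envelope gives
$$
E_s(n)\le\lambda_s(n)\qquad\mbox{and}\qquad E^*_s(n)=O(\lambda_{s+2}(n));
$$
see~\cite{SA}. Most upper bounds for algebraically moving objects rest on these
inequalities. For example, Agarwal, Kaplan, Rubin, and Sharir~\cite{AKRS} use
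envelopes of piecewise polynomial functions to bound the number of changes in
the Voronoi diagram of $n$ moving points, under the distance function of a
convex $k$-gon, by $O(k^4n\lambda_r(n))$. The constant $r$ depends on the degree
of the motion.

The inequalities use nothing about the functions except how often two of them
cross. Every sequence of order $s$ does arise from some continuous functions
with at most $s$ crossings per pair, but those functions are made to order. In
this paper we ask whether the extremal behavior also occurs for the algebraic
functions to which the bounds are applied.

\paragraph{Related work.}
Davenport and Schinzel~\cite{DS} introduced their sequences to study envelopes
of solutions of a linear differential equation, and Atallah~\cite{At} brought
them to the geometry of moving points. Hart and Sharir~\cite{HS} proved that
$\lambda_3(n)=\Theta(n\alpha(n))$, and Agarwal, Sharir, and Shor~\cite{ASS}
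proved that
\begin{equation}\label{eq:lambda4}
\lambda_4(n)=\Theta\bigl(n2^{\alpha(n)}\bigr).
\end{equation}
By the work of Nivasch~\cite{Ni} and Pettie~\cite{Pe}, building on~\cite{ASS},
$\lambda_5(n)=\Theta(n\alpha(n)2^{\alpha(n)})$, and
$\lambda_s(n)=n2^{(1+o(1))\alpha(n)^t/t!}$ for $s\ge6$, where
$t=\lfloor (s-2)/2\rfloor$.

Much less is known about geometric realizations. Wiernik and Sharir~\cite{WS}
showed that line segments attain the order-three bound, so
$E^*_1(n)=\Theta(n\alpha(n))$. Shor simplified their construction and deduced
that $E_4(n)=\Omega(n\alpha(n))$; see~\cite[Chapter~4]{SA}. As far as we know,
no family of algebraic curves of bounded degree has since been shown to exceed
$n\alpha(n)$. The realizability of the higher orders is raised as a problem
in~\cite{SA}, and again in~\cite{Pe,NiZone}. Parabolic arcs, which correspond to
order four, are the first unknown case. There was reason for doubt:
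Nivasch~\cite{NiZone} showed that the sequences of Hart and Sharir already
cannot be realized by chords of a circle.

For the Euclidean Delaunay triangulation of moving points,
Guibas, Mitchell, and Roos~\cite{GMR} gave a near-cubic upper bound on the
number of changes, and Rubin~\cite{Ru} proved an $O(n^{2+\eps})$ bound for
linear motion at unit speed. Near-quadratic bounds for polygonal distance
functions are due to Chew~\cite{Chew} and to Agarwal et al.~\cite{AKRS}. The
standard lower bound in these settings is $\Omega(n^2)$. Feeding Shor's quartics
into the reduction of Section~\ref{sec:kinetic} would raise it to
$\Omega(n^2\alpha(n))$.

\paragraph{Our contribution.}
We solve the realization problem for order four, and go past order five. Our
main result (Theorem~\ref{thm:main}) is that
$$
E_4(n),\ E^*_2(n)=\Theta\bigl(n2^{\alpha(n)}\bigr)
\qquad\mbox{and}\qquad
E_6(n),\ E^*_4(n)=\Omega\bigl(n4^{\alpha(n)}\bigr).
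$$
The first pair of bounds determines the worst case, up to a constant factor, in
several other classical problems (Section~\ref{sec:curves}). These are a single
face in an arrangement of circular arcs or of ellipses, the nearest neighbor of
a fixed point among uniformly accelerating points, and the original question
of Davenport and Schinzel for equations of order five. The second pair does not
match $\lambda_6(n)$, and we leave that gap open.

Two ingredients of the proof come from earlier work. The underlying double
recursion is, for order four, that of Agarwal, Sharir, and Shor~\cite{ASS}, in
the simplified form of Nivasch~\cite{Ni}. The idea of planting tiny copies of
one configuration along the envelope of another goes back to Wiernik and Sharir
and to Shor. In the constructions for segments, each segment is adjusted at
just one place, its endpoint. At order four a curve takes part in $2^i$ planted
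copies, with $i$ unbounded, while it has only a few parameters.

We overcome this by proving a stronger statement: \emph{any} finite family of
parabolas can be reproduced, approximately and at a small scale, in many
windows at once, so that each curve serves $2^i$ windows
(Section~\ref{sec:layouts}). The inductive step asks for a new family of
parabolas that shows a prescribed picture in two places, and then reproduces
that family by induction (Section~\ref{sec:construct}). No curve is ever
adjusted after it has been built. The same statement holds for quartics, and
combining the two cases gives the bound for degree six
(Section~\ref{sec:count}).

\paragraph{Kinetic Voronoi diagrams.}
Points moving in the plane with constant accelerations can cause
$\Omega(n^22^{\alpha(n)})$ changes in their Euclidean Voronoi diagram, and cubic
trajectories can cause $\Omega(n^24^{\alpha(n)})$ changes
(Section~\ref{sec:kinetic}). The same bounds hold for every convex polygonal
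distance function, with trajectories of degree four and six. Thus the factor
$\lambda_r(n)$ in the bound of~\cite{AKRS} cannot be replaced by
$n\,\alpha(n)^{O(1)}$, or even by $\lambda_5(n)$.

\section{Frames and layouts}
\label{sec:layouts}

In this section we define the objects that the recursion produces.

\paragraph{Some notations.}
Fix $d\in\{2,4\}$. Let $\P$ be the space of real polynomials of degree at most
$d$. For $p\in\P$, let $\lead(p)$ be the coefficient of $t^d$, which may be zero
or negative. For $\eta>0$ put $U_\eta=[-1/\eta,1/\eta]$. Functions are allowed
to take the value $+\infty$.

\paragraph{Curves.}
The construction is carried out for one of the following two kinds of
\emph{curves}, chosen in advance:
\begin{itemize}
\item[(i)] functions that agree with a member of $\P$ on a compact interval and
equal $+\infty$ elsewhere, or
\item[(ii)] polynomials of degree exactly $d+2$ with a positive leading
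coefficient.
\end{itemize}
Both kinds have the following two properties.
\begin{itemize}
\item[(C1)] Every $p\in\P$ can be uniformly approximated by curves on any
compact interval. (Restrict $p$, or add $\eps t^{d+2}$ to it.)
\item[(C2)] Every curve $a$ is bounded from below on compact sets, and
$a(t)/t^d\to+\infty$ as $|t|\to\infty$.
\end{itemize}

\paragraph{Frames.}
A \emph{frame} is a triple $w=(c,\sigma,g)$, where $c\in\reals$,
$\sigma\in\reals\setminus\{0\}$, and $g$ is a polynomial of degree less than
$d$. It acts on functions, and on subsets $U\subseteq\reals$, by
$$
(wa)(t)=g(t)+\sigma^d\,a\Bigl(\frac{t-c}{\sigma}\Bigr),
\qquad wU=c+\sigma U .
$$
The frames form a group under composition. We call
$$
(w^{-1}a)(u)=\sigma^{-d}\,(a-g)(c+\sigma u)
$$
the \emph{view} of $a$ in $w$. Since $d$ is even, frames preserve the pointwise
order of functions and map curves to curves, even when $\sigma<0$. They also
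map $\P$ to itself, and
$$
\lead(wp)=\lead(p)\qquad\mbox{for all } p\in\P .
$$

We say that $a$ \emph{$\eta$-matches} $p\in\P$ in $w$ if $|w^{-1}a-p|<\eta$
throughout $U_\eta$. We say that $a$ is \emph{$\eta$-high} in $w$ if
$w^{-1}a>1/\eta$ throughout $U_\eta$. The next lemma lets us pass these
properties from one scale to a smaller one.

\begin{lemma}\label{lem:stable}
Let $W$ be a finite set of frames, let $\T\subset\P$ be finite, and let
$\eta>0$. Every sufficiently small $\theta>0$ has the following properties, for
all $w\in W$ and $T,p\in\T$.
\begin{itemize}
\item[(a)] $wU_\eta\subseteq U_\theta$.
\item[(b)] Every function that exceeds $1/\theta$ on $U_\theta$ is $\eta$-high
in $w$.
\item[(c)] If $T$ $\eta$-matches $p$ in $w$ (resp., is $\eta$-high in $w$), then
the same is true of every function that differs from $T$ by less than $\theta$
on $U_\theta$.
\end{itemize}
\end{lemma}

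\begin{proof}
Let $w=(c,\sigma,g)$. The interval $wU_\eta$ is compact and $g$ is bounded on
it, which gives (a) and (b). The hypothesis in (c) is a strict inequality
between continuous functions on a compact interval, so it holds with some
margin. The view changes by less than $\sigma^{-d}\theta$, which is within that
margin for small $\theta$.
\end{proof}

\paragraph{Layouts.}
Let $\Phi=(F_1,\ldots,F_j)$ be a sequence of members of $\P$. A set of
\emph{guards} for $\Phi$ is a finite, possibly empty, set $\Gamma\subset\P$ such
that $\lead(G)>\lead(F_l)$ for all $G\in\Gamma$ and all $l$. For an integer
$i\ge0$, an \emph{$(i,\Phi,\Gamma,\eta)$-layout} consists of a finite set of
frames, called \emph{windows}, a finite indexed family of curves, and, for each
window $w$, a list $a_1(w),\ldots,a_j(w)$ of $j$ distinct members of the family.
These curves are said to be \emph{incident} to $w$. We require that
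\begin{itemize}
\item[(L1)] each curve is incident to exactly $2^i$ windows;
\item[(L2)] $a_l(w)$ $\eta$-matches $F_l$ in $w$, for every $l$, and every curve
not incident to $w$ is $\eta$-high in $w$; and
\item[(L3)] for distinct windows $w,w'$, the intervals $wU_\eta$ and $w'U_\eta$
are disjoint, and $wG$ is $\eta$-high in $w'$ for every $G\in\Gamma$.
\end{itemize}
Conditions (L1) and (L2) say that every window shows a small copy of $\Phi$,
with everything else far above it. Condition (L3) reserves room for later
steps: a guard can be placed in any one window without disturbing the others.
By (L1), a layout with $N$ windows has $jN/2^i$ curves.

\section{Constructing the layouts}
\label{sec:construct}

We first show how one picture can be displayed in several frames so that each
polynomial is used twice. We then iterate this step.

\subsection{Splitting a window}

For an integer $J\ge1$ put
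$$
(\nu(J),\mu(J))=
\begin{cases}
(2,\,J) & \mbox{if } d=2,\\
(2J,\,J^2) & \mbox{if } d=4.
\end{cases}
$$

\begin{lemma}\label{lem:split}
Let $T_1,\ldots,T_J\in\P$ satisfy $\lead(T_x)=K$ for all $x$, and let $K'>K$ and
$\theta>0$. Let $\H$ be a finite set of functions $a$, each satisfying
$\liminf_{|t|\to\infty}a(t)/t^d>K$. Then there exist a set $V$ of $\nu(J)$
frames, an indexed family $\Psi$ of $\mu(J)$ polynomials $\psi\in\P$ with
$\lead(\psi)<K'$, and, for each $v\in V$, a list
$\psi_1(v),\ldots,\psi_J(v)$ of distinct members of $\Psi$, such that
\begin{itemize}
\item[(S1)] each member of $\Psi$ is listed for exactly two frames;
\item[(S2)] $\psi_x(v)$ $\theta$-matches $T_x$ in $v$, for every $x$, and the
members of $\Psi$ not listed for $v$ are $\theta$-high in $v$; and
\item[(S3)] for distinct $v,v'\in V$, the intervals $vU_\theta$ and $v'U_\theta$
are disjoint, and $va$ is $\theta$-high in $v'$ for every $a\in\H$.
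\end{itemize}
\end{lemma}

\begin{proof}
Write $T_x(u)=Ku^d+R_x(u)$, where $R_x(u)=\sum_{l<d}\xi_{xl}u^l$. The
construction depends on a parameter $\rho>0$, which will tend to $0$. The frames
and the members of $\Psi$ have the form
$$
v=\bigl(c_v,\ \sigma_v,\ g_v\bigr),\quad
g_v(t)=Kt^d-K(t-c_v)^d+\rho\,b_v(t),
\qquad
\psi(t)=Kt^d+\rho\,h(t).
$$
Here $\sigma_v=\pm\rho$, and the centers $c_v$ are distinct and independent of
$\rho$. The polynomials $b_v$ have degree less than $d$, and $h\in\P$. Their
coefficients may depend on $\rho$, but stay bounded as $\rho\to0$. In
particular $\lead(\psi)<K'$ for small $\rho$. The view of $\psi$ in $v$ is
\begin{equation}\label{eq:view}
(v^{-1}\psi)(u)=Ku^d+\rho^{1-d}\,(h-b_v)(c_v+\sigma_vu).
\end{equation}
All the estimates below are uniform for $u\in U_\theta$.

Any such choice satisfies (S3) for small $\rho$. The intervals shrink to
distinct points, so they become disjoint. Let $v\ne v'$ and $a\in\H$, and put
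$t=c_{v'}+\sigma_{v'}u$ and $\tau=(t-c_v)/\sigma_v$. Then
$$
(va)(t)-g_{v'}(t)=g_v(t)-g_{v'}(t)+(t-c_v)^d\,\frac{a(\tau)}{\tau^d}.
$$
As $\rho\to0$ we have $t\to c_{v'}$, $|\tau|\to\infty$, and
$g_v(t)-g_{v'}(t)\to-K(c_{v'}-c_v)^d$. By the assumption on $a$, the right-hand
side is eventually larger than a positive constant. The view of $va$ in $v'$ is
this quantity divided by $\rho^d$, so it tends to $+\infty$.

It remains to choose the data so that (S1) and (S2) hold.

\medskip
\noindent\textbf{(i)} \emph{The case $d=2$.}
Take two frames, with $(c_v,\sigma_v)=(1,\rho)$ and $(-1,-\rho)$, and with
$b_v=0$. For $1\le x\le J$ put
$$
h_x(t)=\tfrac12\xi_{x1}(t^2-1)+\rho\,\xi_{x0},
$$
and list the corresponding polynomial as $\psi_x(v)$ for both frames. Since
$$
\rho^{-1}h_x\bigl(\pm(1+\rho u)\bigr)=\xi_{x1}u+\xi_{x0}+O(\rho),
$$
(S2) follows from (\ref{eq:view}).

\medskip
\noindent\textbf{(ii)} \emph{The case $d=4$.}
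We may assume that the coefficients $\xi_{x3}$ are distinct: otherwise perturb
them so that each $T_x$ changes by less than $\theta/2$ on $U_\theta$, and
replace $\theta$ by $\theta/2$. Let $\delta>0$ be small, and put
$$
\ell_x=-\delta\,\xi_{x3},\qquad r_y=1+\delta\,\xi_{y3}
\qquad(1\le x,y\le J).
$$
These $2J$ numbers are distinct. We use $J$ \emph{left} frames, with centers
$\ell_x$ and $\sigma_v=\rho$, and $J$ \emph{right} frames, with centers $r_y$ and
$\sigma_v=-\rho$. The family $\Psi$ has one member for each pair $(x,y)$. It is
listed as number $y$ for the $x$th left frame and as number $x$ for the $y$th
right frame, so (S1) holds.

Put $L_{xy}=r_y-\ell_x=1+\delta(\xi_{x3}+\xi_{y3})$, and
$$
B_{xy}(t)=\frac{(t-\ell_x)^2(t-r_y)^2}{L_{xy}^2}.
$$
The point of this normalization is that the quadratic term at both double roots
is independent of $x$ and $y$:
\begin{equation}\label{eq:bitangent}
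B_{xy}(\ell_x+\tau)=B_{xy}(r_y-\tau)
=\tau^2-\frac{2\tau^3}{L_{xy}}+\frac{\tau^4}{L_{xy}^2}.
\end{equation}
Let $H_{xy}$ be the polynomial of degree at most three with
$$
H_{xy}(\ell_x)=\rho\,\xi_{y0},\quad H'_{xy}(\ell_x)=\xi_{y1},\quad
H_{xy}(r_y)=\rho\,\xi_{x0},\quad H'_{xy}(r_y)=-\xi_{x1},
$$
and define
$$
h_{xy}=\Bigl(\frac1{2\delta}+\rho\,\xi_{x2}+\rho\,\xi_{y2}\Bigr)B_{xy}
+\rho^2H_{xy}.
$$
Finally, put
$$
\beta_x(\tau)=\Bigl(\frac1{2\delta}+\rho\,\xi_{x2}\Bigr)\tau^2
+\Bigl(\xi_{x3}-\frac1\delta\Bigr)\tau^3 .
$$
We take $b_v(t)=\beta_x(t-\ell_x)$ for the $x$th left frame, and
$b_v(t)=\beta_y(r_y-t)$ for the $y$th right frame.

Substitute $\tau=\rho u$ in (\ref{eq:bitangent}), and use
$1/(\delta L_{xy})=1/\delta-\xi_{x3}-\xi_{y3}+O(\delta)$. This gives
$$
\rho^{-3}\bigl(h_{xy}(\ell_x+\rho u)-\beta_x(\rho u)\bigr)
=\xi_{y3}u^3+\xi_{y2}u^2+\xi_{y1}u+\xi_{y0}+O(\delta)+O_\delta(\rho),
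$$
where only the last implied constant depends on $\delta$. The main term is
$R_y(u)$. Symmetrically,
$$
\rho^{-3}\bigl(h_{xy}(r_y-\rho u)-\beta_y(\rho u)\bigr)
=R_x(u)+O(\delta)+O_\delta(\rho).
$$
We fix a small $\delta$ and then let $\rho\to0$. By (\ref{eq:view}), the listed
polynomials match as required.

If $(x,y)$ is not listed for $v$, then $c_v\notin\{\ell_x,r_y\}$. Hence
$(h_{xy}-b_v)(c_v+\sigma_vu)$ tends to $B_{xy}(c_v)/(2\delta)>0$, and the view
(\ref{eq:view}) tends to $+\infty$. This proves (S2).
\end{proof}

\subsection{The recursion}

Define $N(i,j)$, for $i,j\ge0$, by $N(0,j)=N(i,0)=1$ and, for $i,j\ge1$,
\begin{equation}\label{eq:N}
N(i,j)=J\cdot\nu(J)\cdot N\bigl(i-1,\mu(J)\bigr),
\qquad\mbox{where } J=N(i,j-1).
\end{equation}

\begin{theorem}\label{thm:layout}
Let $d\in\{2,4\}$, and fix either kind of curves. For all $i,j\ge0$, every
sequence $\Phi$ of $j$ members of $\P$, every set $\Gamma$ of guards for $\Phi$,
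and every $\eta>0$, there exists an $(i,\Phi,\Gamma,\eta)$-layout with $N(i,j)$
windows.
\end{theorem}

\begin{proof}
We use induction on $(i,j)$, in lexicographic order. If $j=0$, take one window
and no curves. If $i=0$, take the identity frame as the only window, and
approximate each $F_l$ on $U_\eta$ by a curve, using (C1).

Let $i,j\ge1$. Reorder $\Phi$ so that $\lead(F_j)$ is maximal. We may assume that
it is strictly larger than the other leading coefficients. Indeed, we can add
$\eps t^d$ to $F_j$ and replace $\eta$ by $\eta/2$. For small $\eps>0$, the set
$\Gamma$ remains a set of guards, and a layout for the new data is a layout for
the old data. Put $K=\lead(F_j)$, and fix $K'>K$ such that $K'\le\lead(G)$ for
all $G\in\Gamma$.

\medskip
\noindent\textbf{\textit{The bottom layout.}}
The set $\Gamma\cup\{F_j\}$ is a set of guards for $(F_1,\ldots,F_{j-1})$. By
induction there is an $(i,(F_1,\ldots,F_{j-1}),\Gamma\cup\{F_j\},\eta)$-layout
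$\B$, with windows $w_1,\ldots,w_J$, where $J=N(i,j-1)$. Put
$$
T_x=w_xF_j\qquad(1\le x\le J).
$$
Then $\lead(T_x)=K$. The view of $T_x$ in $w_x$ is $F_j$, and by (L3) it is
$\eta$-high in every other window of $\B$. So $T_1,\ldots,T_J$ are exactly the
functions that $\B$ lacks. Choose $\theta$ by Lemma~\ref{lem:stable}, applied to
the windows of $\B$, the set $\{F_j,T_1,\ldots,T_J\}$, and $\eta$.

\medskip
\noindent\textbf{\textit{The splitting.}}
Let $\H$ consist of the curves of $\B$ and the polynomials $w_xG$, for
$1\le x\le J$ and $G\in\Gamma$. By (C2), and since $\lead(w_xG)\ge K'$, we may
apply Lemma~\ref{lem:split} to $T_1,\ldots,T_J$, $K'$, $\theta$, and $\H$. Let
$V$ and $\Psi$ be its output. Choose $\eta'$ by Lemma~\ref{lem:stable}, applied
to the frames $V$, the set $\Psi\cup\{T_1,\ldots,T_J\}$, and $\theta$.

\medskip
\noindent\textbf{\textit{The top layout.}}
By (C2), there is a constant $C$ such that $G_0(t)=K't^d-C$ lies below all the
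curves $va$, for $v\in V$ and $a$ a curve of $\B$. Put
$$
\Gamma'=\{G_0\}\cup\{vw_xG \mid v\in V,\ 1\le x\le J,\ G\in\Gamma\}.
$$
Every member of $\Gamma'$ has leading coefficient at least $K'$, so $\Gamma'$ is
a set of guards for $\Psi$. Moreover,
\begin{equation}\label{eq:guard}
\mbox{for all $v\in V$ and $a\in\H$, there is $G'\in\Gamma'$ with $va\ge G'$.}
\end{equation}
By induction there is an $(i-1,\Psi,\Gamma',\eta')$-layout $\A$, with
$N(i-1,\mu(J))$ windows.

\medskip
\noindent\textbf{\textit{The new layout.}}
Its windows are the products $zvw_x$, where $z$ is a window of $\A$, $v\in V$,
and $1\le x\le J$. Its curves are the curves of $\A$, which we call \emph{top}
curves, and the \emph{bottom} curves $zva$, where $a$ is a curve of $\B$. The
curves incident to $zvw_x$ are $zv\,a_l(w_x)$, for $l<j$, and, as the $j$th
curve, the top curve that is incident to $z$ in the role of $\psi_x(v)$.

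We have $zvw_xU_\eta\subseteq zvU_\theta\subseteq zU_{\eta'}$. Hence the
intervals of the new windows are pairwise disjoint, by (L3) for $\A$ and $\B$ and
by (S3). The number of windows is given by (\ref{eq:N}). A bottom curve is
incident to $2^i$ windows, as in $\B$. A top curve is incident to $2^{i-1}$
windows of $\A$, and by (S1) each of them gives rise to two incidences. So (L1)
holds.

To verify the remaining conditions, note that by the choice of $\eta'$ and
$\theta$, for any function,
\begin{equation}\label{eq:chain}
\mbox{$\eta'$-high in $z$}\ \Longrightarrow\
\mbox{$\theta$-high in $zv$}\ \Longrightarrow\
\mbox{$\eta$-high in $zvw_x$}.
\end{equation}

Consider first a top curve $f$ and a window $zvw_x$. If $f$ is not incident to
$z$, then it is $\eta'$-high in $z$, and (\ref{eq:chain}) applies. Otherwise $f$
$\eta'$-matches in $z$ the member $\psi$ of $\Psi$ whose role it plays. By the
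choice of $\eta'$, the function $z^{-1}f$ then satisfies what (S2) asserts for
$\psi$. If $\psi$ is not listed for $v$, then $f$ is $\theta$-high in $zv$, and
(\ref{eq:chain}) applies again. If $\psi=\psi_y(v)$, then $f$ $\theta$-matches
$T_y$ in $zv$. By the choice of $\theta$, it therefore $\eta$-matches $F_j$ in
$zvw_y$, and is $\eta$-high in $zvw_x$ for $x\ne y$. This proves (L2) for the top
curves.

The bottom curves, and the polynomials $zvw_yG$ that appear in (L3), all have
the form $zva$ with $a\in\H$. Consider such a function and a window $z'v'w_x$.
If $z'\ne z$, then $zva$ is $\eta'$-high in $z'$, by (\ref{eq:guard}) and by (L3)
for $\A$. If $z'=z$ and $v'\ne v$, then it is $\theta$-high in $zv'$, by (S3). In
both cases it is $\eta$-high in $z'v'w_x$, by (\ref{eq:chain}). Finally, if
$z'=z$ and $v'=v$, then its view is $w_x^{-1}a$, and the required property is
(L2) or (L3) for $\B$. This completes the proof.
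\end{proof}

\section{Bounding the complexity of the envelope}
\label{sec:count}

Put $A_1(x)=2x$ and $A_{k+1}(x)=A_k^{(x)}(1)$, where the superscript denotes
iteration. Thus $A_k(x)\ge A_2(x)=2^x$ for $k\ge2$. We take
$\alpha(n)=\min\{k \mid A_k(k)\ge n\}$. The other standard definitions differ
from this one by an additive constant, which does not affect our statements.

\paragraph{The number of windows.}
The next lemma holds for both values of $d$.

\begin{lemma}\label{lem:size}
$N(i,j)\le A_{i+2}(4j)$ for all $i,j\ge0$.
\end{lemma}

\begin{proof}
This is clear if $i=0$ or $j=0$. Otherwise put $f=A_{i+1}$ and
$y=A_{i+2}(4j-4)$, so that $A_{i+2}(4j)=f^{(4)}(y)$. By induction, the number
$J$ in (\ref{eq:N}) is at most $y$, and $N(i,j)\le2y^2f(4y^2)$. For integers
$y\ge1$ we have $f(f(y))\ge2^{2^y}\ge4y^2$. Hence $z=f^{(3)}(y)$ satisfies
$z\ge f(4y^2)\ge4y^2$, and
$$
N(i,j)\le z^2/2\le2^z\le f(z)=A_{i+2}(4j). \qedhere
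$$
\end{proof}

\paragraph{The number of exchanges.}
An \emph{exchange} of a finite family of functions is a closed interval such
that, at each of its endpoints, the minimum is finite and is attained by just
one member of the family, and these two members are different. We say that the
family \emph{has $m$ exchanges} if it has $m$ pairwise disjoint ones. Its lower
envelope then has more than $m$ pieces. Exchanges depend on finitely many
strict inequalities, so they survive small perturbations of the functions.

\begin{lemma}\label{lem:exchange}
If $\Phi=(F_1,\ldots,F_j)$ has $m$ exchanges, then there is a family of
$jN(i,j)/2^i$ curves, of either kind, that has $mN(i,j)$ exchanges.
\end{lemma}

\begin{proof}
Take an $(i,\Phi,\emptyset,\eta)$-layout. Let $\eta$ be so small that $U_\eta$
contains the $m$ exchanges of $\Phi$, and that at their endpoints the minimum of
$\Phi$ is smaller, by more than $2\eta$, than the values of the other members
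of $\Phi$ and than $1/\eta$. By (L2), if $I$ is one of these exchanges and $w$ is
a window, then $wI$ is an exchange of the layout. By (L3), all these intervals
are disjoint.
\end{proof}

We now apply the lemma twice, and obtain the main result of the paper.

\begin{theorem}\label{thm:main}
The maximum complexity of the lower envelope of $n$ polynomials of degree four,
and that of $n$ parabolic arcs, are both $\Theta(n2^{\alpha(n)})$. For $n$
polynomials of degree six, and for $n$ arcs of degree four, the maximum is
$\Omega(n4^{\alpha(n)})$. The lower bounds are attained by families that have
that many exchanges, and in which the polynomials have positive leading
coefficients.
\end{theorem}

\begin{proof}
The upper bounds follow from (\ref{eq:lambda4}).

Let $d=2$ and $\Phi=(u,-u)$, which has the exchange $[-1,1]$. By
Lemma~\ref{lem:exchange}, there is a family of $n_i=2N(i,2)/2^i$ curves with
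$2^{i-1}n_i$ exchanges. Depending on the kind chosen, these curves are arcs of
degree two or polynomials of degree four.

Next let $d=4$, and let $\Phi$ be the family of $n_i$ quartics just constructed.
Write $N'$ for the value of $N(i,n_i)$ when $d=4$. By Lemma~\ref{lem:exchange},
there is a family of $n'_i=n_iN'/2^i$ curves with
$$
2^{i-1}n_i\cdot N'=2^{2i-1}n'_i
$$
exchanges. These curves are arcs of degree four or polynomials of degree six.

Put $f=A_{i+2}$. By Lemma~\ref{lem:size}, $n_i\le2f(8)$, so
$4n_i\le f^{(2)}(8)$, and
$$
n'_i\le n_if(4n_i)\le f(4n_i)^2\le f^{(2)}(4n_i)\le f^{(4)}(8).
$$
Since $f^{(3)}(1)\ge8$, both $n_i$ and $n'_i$ are at most
$f^{(7)}(1)=A_{i+3}(7)$.

Given a large $n$, let $i$ be the largest integer with $A_{i+3}(7)\le n$. Then
$n<A_{i+7}(i+7)$, so $i\ge\alpha(n)-7$. Take $\lfloor n/n_i\rfloor$ horizontal
translates of the first family. All the curves tend to $+\infty$ in both
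directions, so if the translates are sufficiently far apart, then each keeps its
exchanges. They contain at least $n/2$ curves in total, and thus have at least
$2^{i-2}n$ exchanges. Complete the family to $n$ curves by adding further curves
far away. The same procedure, applied to the second family, yields at least
$2^{2i-2}n$ exchanges.
\end{proof}

\section{Planar curves and moving points}
\label{sec:apps}

In this section we transfer Theorem~\ref{thm:main} to other settings. Each
reduction approximates the given functions on a compact interval that contains
all their exchanges.

\subsection{Tight bounds of order four}
\label{sec:curves}

\begin{cor}\label{cor:tight}
The maximum of each of the following quantities is $\Theta(n2^{\alpha(n)})$.
\begin{itemize}
\item[(a)] The complexity of the lower envelope of $n$ $x$-monotone circular
arcs, and that of a single face in an arrangement of $n$ circular arcs.
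\item[(b)] The complexity of a single face in an arrangement of $n$ ellipses.
\item[(c)] The number of times that the nearest neighbor of the origin changes,
among $n$ points moving in the plane along trajectories of degree at most two.
\item[(d)] The complexity of the lower envelope of $n$ solutions of any fixed
homogeneous linear differential equation of order five with constant
coefficients and real characteristic roots.
\end{itemize}
\end{cor}

\begin{proof}
A face in an arrangement of $n$ Jordan arcs, each pair crossing at most $s$
times, has complexity $O(\lambda_{s+2}(n))$~\cite{GSS}. For closed Jordan curves
the bound is $O(\lambda_s(n))$~\cite{SS}. In (c) and (d) we have an envelope of
functions that cross pairwise at most four times. So all the upper bounds follow
from (\ref{eq:lambda4}), and we turn to the lower bounds.

(a) Take the arcs of Theorem~\ref{thm:main}. In each window the two incident
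arcs cross, while all other arcs are strictly higher or absent. This crossing is
a vertex of the envelope and of the unbounded face, and such a vertex persists
under small uniform perturbations. Perturb each arc $y=p(t)$ so that
$k=\lead(p)\ne0$. The equation $y=\eps p(t)+\eps ky^2$ describes a circle. For
small $\eps$, this circle has a branch $y=\eps p(t)+O(\eps^3)$ over the domain of
the arc. After division by $\eps$, these circular arcs converge uniformly to the
original ones.

(b) For each quartic $p(t)=\sum_lc_lt^l$ of Theorem~\ref{thm:main}, consider the
conic
$$
y=t^2+\eps\,\bigl(c_4y^2+c_3ty+c_2t^2+c_1t+c_0\bigr).
$$
Since $c_4>0$, it is an ellipse for small $\eps>0$. Over a fixed compact interval
its lower boundary is $y=t^2+\eps p(t)+O(\eps^2)$. Hence every exchange of the
quartics yields a vertex of the unbounded face of the ellipses.

(c) Add a common constant to the quartics so that they become positive. A
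positive quartic factors as $q\bar q$, with $q$ a complex quadratic. Hence it is
the squared distance from the origin of the moving point
$(\mathrm{Re}\,q(t),\mathrm{Im}\,q(t))$.

(d) Given a quartic $p$ and $0<\eps<1$, let $f_\eps$ be the solution whose
Taylor polynomial of degree four at $0$ is $\eps^4p(t/\eps)$. Its initial values
are bounded independently of $\eps$, and therefore so is its fifth derivative on
$[-1,1]$. Thus $\eps^{-4}f_\eps(\eps u)=p(u)+O(\eps)$ on compact sets.
\end{proof}

\subsection{Kinetic Voronoi diagrams and Delaunay triangulations}
\label{sec:kinetic}

Let $Q$ be a disk or a convex polygon, and let $P$ be a set of points in general
position. Three points of $P$ form a triangle of the \emph{$Q$-Delaunay
triangulation} if they lie on the boundary of a homothetic copy of $Q$ with no
point of $P$ in its interior. These triangles correspond to the vertices of the
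$Q$-Voronoi diagram. As in~\cite{AKRS}, flips that occur at the same moment are
counted separately, so each topological change destroys at most two triangles.
The \emph{degree} of a motion is the largest degree of the polynomials that give
the coordinates of the points.

The reduction uses the familiar device of a row of stationary points that are
all joined to one moving point.

\begin{lemma}\label{lem:kinetic}
Suppose that polynomials $f_1,\ldots,f_n$, of degree $2r$ and with positive
leading coefficients, have $m$ exchanges. Then there are $2n+1$ moving points
whose $Q$-Delaunay triangulation undergoes at least $nm/2$ topological changes.
The motion has degree at most $r$ if $Q$ is a disk, and at most $2r$ if $Q$ is a
convex polygon. Every sufficiently small perturbation of the trajectories into
general position has the same property.
\end{lemma}

\begin{proof}
We use $n$ moving points $p_1,\ldots,p_n$, and stationary points
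$q_0,\ldots,q_n$ that lie in this order on the $x$-axis, within distance
$\delta$ of the origin. Let $t$ be an endpoint of one of the $m$ exchanges, and
let $f_i$ be the function that is smallest at $t$. We arrange that, at time $t$,
each of the $n$ triangles $\triangle q_kq_{k+1}p_i$ is inscribed in a copy of $Q$
that leaves all other points strictly outside.

\medskip
\noindent\textbf{(i)} \emph{$Q$ is a disk.}
Completing the square, write each $f_l$ as $u_l^2+v_l$, where $u_l$ and $v_l$ have
degree at most $r$, and put $p_l=(\eps u_l,\,1+\eps^2v_l)$. The circle that
touches the $x$-axis at the origin and passes through a point $(x,y)$, with
$y>0$, has diameter $y+x^2/y$. For $p_l(t)$ this equals
$1+\eps^2f_l(t)+O(\eps^4)$. So, for small $\eps$, the circle through $p_i(t)$
leaves the other moving points strictly outside. As $\delta\to0$, the circle
through $q_k$, $q_{k+1}$, and $p_i(t)$ converges to that circle. Its disk meets
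the $x$-axis only in the segment $q_kq_{k+1}$, so it avoids the other stationary
points too.

\medskip
\noindent\textbf{(ii)} \emph{$Q$ is a polygon.}
Choose coordinates in which $Q$ has a unique lowest vertex, at the origin. Let
$z$ be a point in the relative interior of an edge $e$ not incident to that
vertex, and put $p_l=(1+\eps f_l)z$. For small $\eps$, the copy
$(1+\eps f_i(t))Q$ touches $p_i(t)$ at the edge $e$ and leaves the other moving
points strictly outside. Translate this copy so that its two lowest edges pass
through $q_k$ and $q_{k+1}$. Then rescale it about its lowest vertex so that it
touches $p_i(t)$ at $e$ again. Both adjustments tend to zero with $\delta$, so the
other moving points remain outside. The new copy meets the $x$-axis only in the
segment $q_kq_{k+1}$.

\medskip
There are finitely many times $t$ to consider, so one choice of $\eps$, and then
of $\delta$, works for all of them. In both cases the circumscribed copy of $Q$
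varies continuously with the three points that it touches. Hence the triangles
remain Delaunay after a small perturbation of the trajectories.

At the two endpoints of an exchange, the triangle above $q_kq_{k+1}$ has
different apexes. Each of the $m$ disjoint exchanges therefore destroys at least
$n$ triangles, which requires at least $n/2$ topological changes.
\end{proof}

Applying the lemma to the quartics and the sextics of Theorem~\ref{thm:main}
gives the following result.

\begin{theorem}\label{thm:kinetic}
The Euclidean Delaunay triangulation and Voronoi diagram of $n$ points in the
plane can undergo $\Omega(n^22^{\alpha(n)})$ topological changes during a motion
of degree two, and $\Omega(n^24^{\alpha(n)})$ changes during a motion of degree
three. For every convex polygon $Q$, the same bounds hold for the $Q$-Delaunay
triangulation and the $Q$-Voronoi diagram, with motions of degree four and six,
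respectively.
\end{theorem}

\section{Conclusion}

We have shown that the bound $\Theta(n2^{\alpha(n)})$ for Davenport--Schinzel
sequences of order four is attained by the simplest curves to which it applies,
and that polynomials of degree six exceed every sequence of order five. Growth
exponential in $\alpha(n)$ is thus a real feature of algebraic envelopes, and of
the kinetic Voronoi diagrams built on them.

The realization problem remains open for polynomials of degree three, and for
degrees five and higher. For degree five, Theorem~\ref{thm:main} is within a
factor $O(\alpha(n))$ of $\lambda_5(n)$. For degree six the gap is between
$n4^{\alpha(n)}$ and $n2^{(1/2+o(1))\alpha(n)^2}$. The proof of
Theorem~\ref{thm:layout} uses the restriction $d\le4$ only through
Lemma~\ref{lem:split}, and we do not know whether that lemma has an analogue for
larger even $d$. The most interesting question is whether
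$E_s(n)\le n2^{O(\alpha(n))}$ for every fixed $s$. A positive answer would
separate polynomials from general Davenport--Schinzel sequences for all
$s\ge6$.

\begin{thebibliography}{99}
\small

\bibitem{AKRS}
P.~K. Agarwal, H.~Kaplan, N.~Rubin, and M.~Sharir,
Kinetic Voronoi diagrams and Delaunay triangulations under polygonal distance
functions, arXiv:1404.4851, 2014.

\bibitem{ASS}
P.~K. Agarwal, M.~Sharir, and P.~Shor,
Sharp upper and lower bounds on the length of general Davenport--Schinzel
sequences, \emph{J. Combin. Theory Ser. A} 52 (1989), 228--274.

\bibitem{At}
M.~J. Atallah,
Some dynamic computational geometry problems,
\emph{Comput. Math. Appl.} 11 (1985), 1171--1181.

\bibitem{Chew}
L.~P. Chew,
Near-quadratic bounds for the $L_1$ Voronoi diagram of moving points,
\emph{Comput. Geom. Theory Appl.} 7 (1997), 73--80.

\bibitem{DS}
H.~Davenport and A.~Schinzel,
A combinatorial problem connected with differential equations,
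\emph{Amer. J. Math.} 87 (1965), 684--694.

\bibitem{GMR}
L.~J. Guibas, J.~S.~B. Mitchell, and T.~Roos,
Voronoi diagrams of moving points in the plane,
\emph{Proc. 17th Internat. Workshop on Graph-Theoretic Concepts in Computer
Science}, Springer, 1992, 113--125.

\bibitem{GSS}
L.~J. Guibas, M.~Sharir, and S.~Sifrony,
On the general motion-planning problem with two degrees of freedom,
\emph{Discrete Comput. Geom.} 4 (1989), 491--521.

\bibitem{HS}
S.~Hart and M.~Sharir,
Nonlinearity of Davenport--Schinzel sequences and of generalized path
compression schemes, \emph{Combinatorica} 6 (1986), 151--177.

\bibitem{Ni}
G.~Nivasch,
Improved bounds and new techniques for Davenport--Schinzel sequences and their
generalizations, \emph{J. ACM} 57 (2010), Article 17.

\bibitem{NiZone}
G.~Nivasch,
On the zone of a circle in an arrangement of lines,
\emph{Discrete Math.} 340 (2017), 1535--1552.

\bibitem{Pe}
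S.~Pettie,
Sharp bounds on Davenport--Schinzel sequences of every order,
\emph{J. ACM} 62 (2015), Article 36.

\bibitem{Ru}
N.~Rubin,
On kinetic Delaunay triangulations: A near-quadratic bound for unit speed
motions, \emph{J. ACM} 62 (2015), Article 25.

\bibitem{SS}
J.~T. Schwartz and M.~Sharir,
On the two-dimensional Davenport--Schinzel problem,
\emph{J. Symbolic Comput.} 10 (1990), 371--393.

\bibitem{SA}
M.~Sharir and P.~K. Agarwal,
\emph{Davenport--Schinzel Sequences and Their Geometric Applications},
Cambridge University Press, 1995.

\bibitem{WS}
A.~Wiernik and M.~Sharir,
Planar realizations of nonlinear Davenport--Schinzel sequences by segments,
\emph{Discrete Comput. Geom.} 3 (1988), 15--47.

\end{thebibliography}

\end{document}
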